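# Bouncing ball eigenfunctions of the Bunimovich stadium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bunimovich stadium has Dirichlet eigenfunctions that are asymptotic in $L^2$ to the product eigenfunctions of its rectangle. In the limit, all of their mass lies on the bouncing ball orbits. This holds for every length of the rectangle outside a set of Hausdorff dimension at most $6/7$. For almost every length there are at least $cE^{5/8}(\log E)^{-2}$ such eigenfunctions below energy $E$.

## 1. Introduction

A *cap* is a region $\mathcal C=\{0\le x<d,\ |y|<Y(x)\}$ bounded on the right by a smooth arc of positive curvature, with horizontal tangents at its endpoints $(0,\pm\pi/2)$. Thus
$$-Y'(x)\ge cx\ \text{ on }[0,d),\qquad |Y'(x)|\le Cx\ \text{ on }[0,d/2].$$
Put $Y=\pi/2$ for $x\le0$. For $t>0$ let
$$S_t=\{|x|<t+d,\ |y|<Y(|x|-t)\},\qquad R_t=(-t,t)\times(-\tfrac\pi2,\tfrac\pi2).$$
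When $\mathcal C$ is a half disc, $S_t$ is the Bunimovich stadium. Let $H_t$ be the positive Dirichlet Laplacian on $S_t$. With $e_j(y)=\sqrt{2/\pi}\,\sin j(y+\frac\pi2)$, the eigenfunctions and eigenvalues of the rectangle are
$$\psi_{n,m}=t^{-1/2}\sin\frac{m\pi(x+t)}{2t}\,e_n(y)\,\mathbf 1_{R_t},\qquad E_{n,m}(t)=n^2+\Big(\frac{m\pi}{2t}\Big)^2 .$$

A density one sequence of stadium eigenfunctions equidistributes [GL]. Numerically, however, some eigenfunctions resemble $\psi_{n,m}$ with $m\ll n$. O'Connor and Heller [OH] argued that these *bouncing ball modes* persist at arbitrarily high energy.

Christianson [Ch, §6] applied resolvent estimates for cylindrical trapping to limit how fast such modes can concentrate in certain smooth billiards. He recorded the belief that eigenfunctions concentrating on the entire rectangle do exist. He also noted that his method does not reach the stadium, where he suggested that the relevant length scale at frequency $\lambda$ is $\lambda^{-1/2}$. We prove existence in the stadium by means of an estimate at that scale.

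### Previous results

- Burq–Zworski [BZ], Burq–Hassell–Wunsch [BHW] and Hillairet–Marzuola [HM] proved restrictions on concentration.
- Hassell [Ha] proved that for almost every $t$ some quantum limit of the stadium gives *positive* mass to the bouncing ball orbits. Hence quantum unique ergodicity (QUE) fails. Li and Liu [LL] deduced non-equidistribution in physical space for almost every $t$.
- Li and Zworski [LZ] considered horizontally stretched stadia, which have elliptical caps. For *almost every stretching factor* they obtained a sequence of eigenfunctions concentrating on the closed rectangle. Their theorem does not cover circular caps. They stress that it does not assert closeness of the eigenfunctions to $\psi_{n,m}$, and it gives no rate or count.

### New results

Fix any cap, for example the half disc. Eigenfunctions are normalized in $L^2$.

**Theorem 1.**

**(a)** There is a set $\mathcal X\subset(0,\infty)$ of Hausdorff dimension at most $6/7$ with the following property. For every $t\notin\mathcal X$ and every $m\ge1$ there are $n_i\to\infty$ and eigenfunctions $H_tu_i=E_iu_i$ with
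$$\|u_i-\psi_{n_i,m}\|_{L^2(S_t)}\to0,\qquad E_i-E_{n_i,m}(t)\to0 .$$

**(b)** Call $(n,m)$ *realized* if $H_t$ has a simple eigenvalue $E$ with an eigenfunction $u$ such that
$$\|u-\psi_{n,m}\|\le m\,n^{-1/4}(\log n)^{3/2},\qquad |E-E_{n,m}(t)|\le m^2n^{-1/2}(\log n)^{3/2}.$$
For almost every $t$ and every $m$, the pair $(n,m)$ is realized for a density one set of $n$.

**(c)** For almost every $t$, a density one subset of the pairs with $m\le n^{1/4}(\log n)^{-2}$, ordered by $n$, is realized. For all large $E$ this gives at least $cE^{5/8}(\log E)^{-2}$ orthonormal bouncing ball eigenfunctions with eigenvalue at most $E$.

In particular, for $t\notin\mathcal X$ each of the probability measures
$$\frac1{\pi t}\sin^2\frac{m\pi(x+t)}{2t}\,\mathbf 1_{R_t}\,dx\,dy\otimes\tfrac12\big(\delta_{(0,1)}+\delta_{(0,-1)}\big)$$
is a quantum limit. The lengths for which the stadium could be QUE therefore form a set of dimension at most $6/7$.

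We do not prove that $\mathcal X$ can be taken empty. Nor do we reach the count $E^{3/4}$ predicted in [BSS, Ta, LBK].

Theorem 1 follows from a statement at finite energy.

**Theorem 2.** For each compact interval $\mathcal T\subset(0,\infty)$ there is a constant $C$ with the following property. Let $n\ge C$, $m\ge1$, $t_0\in\mathcal T$, $0<\eta_1\le\eta_2$ and $0<\varepsilon\le1$. Put
$$\ell=n^{-1/2},\qquad\gamma=m^2\ell,\qquad I=[t_0,t_0+\ell],\qquad E_0=E_{n,m}(t_0).$$
For all $t\in I$ outside a set of measure at most $C(\gamma/\eta_1+\eta_2/\varepsilon^2)\,\ell$, the operator $H_t$ has exactly one eigenvalue in $[E_0-\eta_2,E_0+\eta_2]$, counted with multiplicity. This eigenvalue lies within $\eta_1$ of $E_0$ and has an eigenfunction with $\|u-\psi_{n,m}\|\le\varepsilon$.

### Method

The main new estimate, Theorem 3, is deterministic and concerns a cap attached to a half-infinite strip. It implies that a wave of horizontal wavenumber $k\ll\sqrt n$ in the $n$-th transverse mode is reflected as if by a Dirichlet wall, with error $O(k/\sqrt n)$. A harmonic measure argument in $t$ then produces an eigenvalue near $E_0$. An orthogonality relation in $t$ shows that, for most $t$, every eigenfunction with eigenvalue near $E_0$ has little mass in the other transverse modes.

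Several tools have precedents. Varying $t$ is Hassell's idea. Rellich–Morawetz identities were used in these geometries in [BHW, CD], and the norm $N$ in §2.2 is of the type used by Perthame and Vega [PV]. The scattering description of eigenvalues follows Doron and Smilansky [DS]. Lemma 5 is an analogue of Wegner's estimate [We]. Harmonic measure, in the stretching parameter, is used in [LZ].

## 2. The capped waveguide

Let $\Omega=\{x<d,\ |y|<Y(x)\}$, a $C^{1,1}$ domain, and let $\lambda\notin\mathbb N$ be large. A *wave* is a bounded function $u\in H^2_{\rm loc}(\overline\Omega)$ with $(\Delta+\lambda^2)u=0$ and $u|_{\partial\Omega}=0$.

For $x\le0$ write $u=\sum_j u_j(x)e_j(y)$. Then
$$u_j=k_j^{-1/2}\big(a_je^{ik_jx}+b_je^{-ik_jx}\big)\quad(j<\lambda),\qquad u_j=u_j(0)e^{\kappa_jx}\quad(j>\lambda),$$
where $k_j=\sqrt{\lambda^2-j^2}$ and $\kappa_j=\sqrt{j^2-\lambda^2}$. Let $u^{\rm ev}$ be the sum of the modes with $j>\lambda$. For $j<\lambda$ the quantity
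$$P_j=|u_j'|^2+k_j^2|u_j|^2=2k_j(|a_j|^2+|b_j|^2)$$
is independent of $x$. Define
$$P(u)=\sum_{j<\lambda}P_j,\qquad Q(u)=\sum_{j<\lambda}\frac{P_j}{\lambda+k_j^2},\qquad\rho=\lambda^{-1/2}.$$

**Theorem 3.** There are $C$ and $\lambda_0$, depending only on the cap, such that every wave with $\lambda\ge\lambda_0$ satisfies
$$\int_{\Omega\cap\{-\rho<x<r\}}|u|^2\le C\,r\,Q(u)\qquad\text{for all }r\ge\rho .$$

At $r=\rho$, a direct multiplier argument gives this with $P(u)/\lambda$ in place of $Q(u)$, which is too weak for our purpose. We gain the additional denominator $k_j^2$ by smoothing $u$ along a vector field tangent to the boundary.

We write $|f|_x$ and $\langle f,h\rangle_x$ for the $L^2(dy)$ norm and inner product on the vertical section at $x$. We also set
$$\|f\|_r^2=\int_{\Omega\cap\{x<r\}}\omega^2|f|^2,\qquad\omega(x)=\min(1,e^{x/\rho}),$$
$$\mathcal E_r(v)=\|v_x\|_r^2+\|x_+v_y\|_r^2+\lambda^2\|x_+v\|_r^2,\qquad x_+=\max(x,0).$$
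In this section, implicit constants depend only on the cap.

### 2.1. A multiplier estimate

**Lemma 4.** Let $\rho\le\delta\le d/6$. Let $v$ be bounded and locally $H^2$ on $\overline\Omega\cap\{x\le3\delta\}$, with $v=0$ on $\partial\Omega$. Suppose $F=(\Delta+\lambda^2)v$ vanishes for $x<0$, so that $P(v)$ is defined. Then
$$\mathcal E_\delta(v)\lesssim\delta P(v)+\delta^2\|F\|_{3\delta}^2+\delta^{-2}\|v\|_{3\delta}^2,\tag{1}$$
$$\|v\|_\delta^2\lesssim\rho^2\mathcal E_\delta(v)+\rho^3P(v).\tag{2}$$
Moreover, every wave satisfies
$$\mathcal E_d(u)\lesssim P(u).\tag{3}$$

*Proof.* Write $P=P(v)$ and $M(x)=|v|_x^2$.

*Proof of (2).* Some $x_1\in[\rho/2,\rho]$ satisfies $M(x_1)\lesssim\rho^{-3}\int_0^\rho x^2M\le\rho\,\mathcal E_\delta(v)$. Since $|(\sqrt M)'|\le|v_x|_x$, we obtain
$$\sup_{[0,\rho]}M\lesssim\rho\,\mathcal E_\delta(v).\tag{4}$$
For $x\le0$ the mode expansion gives $\sqrt{M(x)}\le\sqrt{M(0)}+|x|\sqrt P$. For $x\ge\rho$ we have $1\le\rho^2\lambda^2x^2$. These three bounds give (2).

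*Three identities.* Define
$$p(x)=|v_x|_x^2+\lambda^2|v|_x^2-|v_y|_x^2,\qquad J(x)=\operatorname{Re}\langle v_x,2yv_y+v\rangle_x,$$
$$B(x)=\sum_\pm|\nabla v(x,\pm Y(x))|^2 .$$
Differentiate, substitute $v_{xx}=F-\lambda^2v-v_{yy}$, integrate by parts in $y$, and use $v_x=\mp Y'v_y$ at $y=\pm Y$. This gives
$$M''=4|v_x|_x^2-2p+2\operatorname{Re}\langle F,v\rangle_x,\tag{5}$$
$$p'=Y'B+2\operatorname{Re}\langle F,v_x\rangle_x,\tag{6}$$
$$J'=2|v_y|_x^2-YB+\operatorname{Re}\langle F,2yv_y+v\rangle_x.\tag{7}$$
The identities extend from smooth functions to $H^2$ functions by density. The mode expansion gives
$$p(0)=P,\qquad -M'(0)\le2\sqrt{M(0)P}-4\|\partial_xv^{\rm ev}\|^2_{L^2(x<0)}.\tag{8}$$

*Proof of (1).* Let $\mathcal R$ be the right side of (1). Let $\chi$ be a fixed smooth nonincreasing function of $x/\delta$, equal to $1$ for $x\le2\delta$ and to $0$ for $x\ge3\delta$. Put $\phi(x)=\int_x^\infty\chi$. Then $\phi\le3\delta\chi$ for $x\ge0$, and $\phi\gtrsim\delta$ on $[0,2\delta]$.

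Multiply (5) by $\chi$, integrate over $x>0$, and use (6):
$$4\int\chi|v_x|_x^2+2\int\phi|Y'|B=-M'(0)+\int\chi''M+2\phi(0)P+\operatorname{Re}\int\langle F,4\phi v_x-2\chi v\rangle_x .$$
The modes $j<\lambda$ contribute at most $\rho P$ to $\|v_x\|_0^2$. So (8) and Cauchy–Schwarz yield
$$\|v_x\|_{2\delta}^2+\delta\int_0^{2\delta}xB\,dx\lesssim\mathcal R':=\mathcal R+\sqrt{M(0)P}.\tag{9}$$

Choose $\vartheta$ supported in $[0,2\delta]$, with $\vartheta=x$ on $[0,\delta]$, $0\le\vartheta\le x_+$ and $|\vartheta'|\lesssim1$. Multiply (7) by $\vartheta^2$ and integrate. Using $\vartheta^2\le2\delta x_+$ and Poincaré's inequality $|v|_x\lesssim|v_y|_x$, we get
$$\|\vartheta v_y\|_{L^2}^2\lesssim\delta\int_0^{2\delta}xB\,dx+\big(\|v_x\|_{2\delta}+\delta\|F\|_{2\delta}\big)\|\vartheta v_y\|_{L^2}.$$
Hence $\|\vartheta v\|_{L^2}^2\lesssim\|\vartheta v_y\|^2_{L^2}\lesssim\mathcal R'$. Pairing the equation with $\vartheta^2v$ then gives
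$$\lambda^2\|\vartheta v\|_{L^2}^2=\|\vartheta\nabla v\|_{L^2}^2+\operatorname{Re}\int_\Omega(2\vartheta'v_x+\vartheta F)\,\vartheta\bar v\lesssim\mathcal R'.$$
Thus $\mathcal E_\delta(v)\lesssim\mathcal R+\sqrt{M(0)P}$. By (4) the last term is $\lesssim\sqrt{\mathcal E_\delta(v)\,\rho P}$ and can be absorbed. This proves (1).

*Proof of (3).* Repeat the argument on $[0,d]$ with $F=0$, $\chi=1$, $\phi=2d-x$ and $\vartheta=x$. A wave is smooth up to the boundary near $(d,0)$, so $M,M',p,J$ tend to $0$ as $x\to d$. There are no terms at $x=d$, and the term containing $\chi''$ is absent. ∎

### 2.2. Proof of Theorem 3

Put
$$N^2=\sup_{r\ge\rho}r^{-1}\|u\|_r^2<\infty .$$
Let $K\ge2$ be a large constant and put $\Lambda=K^8$. Implicit constants will not depend on $K$. Take $\lambda_0$ so large that $K\rho\le d/24$. It suffices to show that the assumption
$$Q(u)\le\Lambda^{-4}N^2\tag{10}$$
forces $N=0$, since then $N^2\le\Lambda^4Q(u)$ in every case.

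Fix $\delta\in[K\rho,d/24]$ and put
$$L=\Lambda\lambda\delta,\qquad U=\delta^{1/2}N .$$
Note that $L\rho\ge\Lambda$. Local elliptic estimates on discs of radius $1/\lambda$ give
$$\|u\|_{12\delta}+\lambda^{-1}\|\nabla u\|_{12\delta}+\lambda^{-2}\|\nabla^2u\|_{12\delta}\lesssim\|u\|_{24\delta}\lesssim U.\tag{11}$$

**Step 1: smoothing.** For $x\le d/2$ use the coordinates $(x,s)$, where $s=y/Y(x)$. This change of variables is $C^{1,1}$, so it preserves $H^2$. The derivative in $x$ at fixed $s$ is
$$Z=\partial_x+\beta y\partial_y,\qquad\beta=Y'/Y .$$
The function $\beta$ is Lipschitz, vanishes for $x\le0$, and is smooth for $x\ge0$. Define $T=(1+Z/L)^{-1}$ by
$$Tf(x,s)=L\int_{-\infty}^xe^{-L(x-x')}f(x',s)\,dx' .$$
This operator commutes with $Z$, $s$ and $\partial_s$. Since $L\rho\ge2$, Young's inequality shows that it is uniformly bounded in each norm $\|\cdot\|_r$ with $r\le d/2$.

Set
$$v=Tu,\qquad g=u-v=L^{-1}Zv,\qquad F=(\Delta+\lambda^2)v=[\Delta,T]u .$$
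Both $v$ and $g$ vanish on $\partial\Omega$, and $F=0$ for $x<0$. By (11),
$$\|v\|_{12\delta}\lesssim U,\qquad\|v_y\|_{12\delta}+\|g_y\|_{12\delta}\lesssim\lambda U.$$
In the strip, $T$ multiplies $e^{\pm ik_jx}$ by $(1\pm ik_j/L)^{-1}$. Since $L^2\ge\lambda$, this gives $P(v)\le L^2Q(u)$. By (10),
$$\delta P(v)\le\Lambda^{-2}\lambda^2\delta^2U^2.\tag{12}$$

**Step 2: the commutator.** In the new coordinates,
$$\Delta=Z^2-2\beta s\partial_sZ-\beta's\partial_s+\beta^2(s\partial_s)^2+Y^{-2}\partial_s^2 .$$
For a Lipschitz function $c(x)$, and for the Heaviside function, we have
$$[c,T]=L^{-1}Tc'T,\qquad[\mathbf 1_{x>0},T]f=\mathbf 1_{x>0}\,e^{-Lx}(Tf)(0,s).$$
We estimate the terms of $F$ in $\|\cdot\|_r$ for $0\le r\le12\delta$.

- The term $[\beta,T]s\partial_sZu=T\beta's\partial_sg$ is $O(\|g_y\|_r)$.
- The function $\beta'$ is a multiple of $\mathbf 1_{x>0}$ plus a Lipschitz function. So $[\beta',T]s\partial_su$ is $O(L^{-1/2}|v_y|_0+L^{-1}\lambda U)$.
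- The derivatives of $\beta^2$ and $Y^{-2}$ are $O(\delta)$ for $x\le12\delta$. So the last two terms are $O(L^{-1}\delta\lambda^2U)=O(\Lambda^{-1}\lambda U)$.

To bound the trace at $x=0$, integrate the derivative of $\omega^2|v_y|_x^2$ over $x<0$, where $v_{xy}=Lg_y$:
$$L^{-1}|v_y|_0^2\le2(L\rho)^{-1}\|v_y\|_0^2+2\|v_y\|_0\|g_y\|_0 .$$
Altogether,
$$\|F\|_r^2\lesssim\lambda U\|g_y\|_r+\Lambda^{-1}\lambda^2U^2\lesssim\lambda^2U^2\qquad(0\le r\le12\delta).\tag{13}$$

**Step 3: two applications of Lemma 4.** Apply (1) at scale $4\delta$. By (12), (13) and $\delta^{-2}\le K^{-4}\lambda^2\delta^2$, we obtain $\mathcal E_{4\delta}(v)\lesssim\lambda^2\delta^2U^2$. Since $|g|\lesssim L^{-1}(|v_x|+x_+|v_y|)$, it follows that
$$\|g\|_{4\delta}\lesssim\Lambda^{-1}U.\tag{14}$$

Now $(\Delta+\lambda^2)g=-F$. Pair this equation with $\omega^2\zeta^2g$, where $\zeta(x)$ is a cutoff between $3\delta$ and $4\delta$. We get
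$$\|\nabla g\|_{3\delta}^2\lesssim\lambda^2\|g\|_{4\delta}^2+\|F\|_{4\delta}\|g\|_{4\delta}\lesssim\Lambda^{-1}\lambda^2U^2.$$
The first inequality in (13) therefore improves to $\|F\|_{3\delta}^2\lesssim K^{-4}\lambda^2U^2$. Applying (1) again, at scale $\delta$, gives
$$\mathcal E_\delta(v)\lesssim K^{-4}\lambda^2\delta^2U^2.\tag{15}$$

**Step 4: summing the scales.** Since $u=v+g$, (14) and (15) imply
$$\int_{\delta/2<x<\delta}|u|^2\lesssim K^{-4}\delta N^2\qquad(K\rho\le\delta\le d/24).$$
At $\delta=K\rho$, the estimates (2), (12), (14) and (15) give
$$\|u\|_{K\rho}^2\lesssim K^{-2}U^2=K^{-1}\rho N^2.$$
Finally, (3) and (10) give
$$\int_{x>d/24}|u|^2\lesssim\lambda^{-2}P(u)\lesssim Q(u)\le\Lambda^{-4}N^2 .$$
Summing dyadically, we find $\|u\|_r^2\lesssim K^{-1}rN^2$ for every $r\ge\rho$. Thus $N^2\lesssim K^{-1}N^2$, and $N=0$ if $K$ is large enough. ∎

### 2.3. Energies just above a threshold

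From now on
$$\lambda^2=E=n^2+k^2,\qquad 0<k^2\le n,\qquad\ell=n^{-1/2}.$$
Then $k_n=k$ and $\rho\asymp\ell$. Also
$$k_j\ge\ell^{-1}\ \ (j<n),\qquad\kappa_j\ge\ell^{-1}\ \ (j>n),\qquad\sum_{j<n}k_j^{-1}\le\frac\pi2 .\tag{16}$$
Define
$$\mu(u)=\sum_{j<n}\frac{|a_j|^2+|b_j|^2}{k_j},$$
so that $Q(u)\le2\mu(u)+\ell^2P_n$. Apply Theorem 3 with $r=d$ and $r=\rho$, and use (16) and $|u_n'|^2\le P_n$. This gives
$$\|u\|_{L^2(\mathcal C)}^2+\|u^{\rm ev}\|_{L^2(x<0)}^2+|u_n(0)|^2\lesssim\mu(u)+\ell^2P_n .\tag{17}$$

Green's formula gives $|a|=|b|$ in $\mathbb C^n$. By Theorem 3, a wave with $a=0$ therefore vanishes.

Prescribing $a$ amounts to solving the Helmholtz equation in the cap, with Dirichlet conditions on the arc and
$$u_j'(0)+ik_ju_j(0)=2ik_j^{1/2}a_j\quad(j\le n),\qquad u_j'(0)=\kappa_ju_j(0)\quad(j>n).$$
The weak form of this problem is coercive plus compact, so uniqueness implies existence. Thus each $a\in\mathbb C^n$ determines exactly one wave, and $b=\mathsf S(E)a$ for a unitary matrix $\mathsf S(E)$.

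## 3. Proof of Theorem 2

Constants may now also depend on $\mathcal T$. By increasing $C$, we may assume that
$$\gamma\le c_0\eta_1,\qquad\eta_2\le c_0\varepsilon^2\tag{18}$$
for a small constant $c_0$, since otherwise the theorem is vacuous. In particular, $m\le n^{1/4}$ and $\eta_1,\varepsilon\ge n^{-1/2}$.

Put $W=[E_0-2\eta_2,E_0+2\eta_2]$ and $q(t)=m\pi/2t$. For $t\in I$ we have $|E_{n,m}(t)-E_0|\lesssim\gamma$. Hence $W\subset(n^2,n^2+n]$, and every $E=n^2+k^2\in W$ satisfies
$$k\asymp m,\qquad|k-q(t)|\lesssim\eta_2/m .\tag{19}$$

### 3.1. A model operator

Split functions on $S_t$ into even and odd parts in $x$, and translate the right half of $S_t$ to $\Omega\cap\{x>-t\}$. Then $H_t=H_t^+\oplus H_t^-$, with a Neumann condition at $x=-t$ for $\sigma=+$ and a Dirichlet condition for $\sigma=-$. Up to sign, $\psi_{n,m}$ becomes
$$\psi=\sqrt{2/t}\,\sin(q(t)x)\,e_n(y)\,\mathbf 1_{-t<x<0}$$
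in the sector $\sigma_m=(-1)^{m+1}$.

Define $\widetilde H_t^\sigma$ by imposing the condition at $x=-t$ only on the modes $j\le n$, and letting the modes $j>n$ continue to $-\infty$. Precisely, it is the self-adjoint operator on
$$\{u\in L^2(\Omega):u_j(x)=0\text{ for }j\le n,\ x<-t\}$$
given by the form $\int_{\Omega\setminus\{x=-t\}}|\nabla u|^2$. Functions in the form domain vanish on $\partial\Omega$, and their modes $j>n$ are continuous at $-t$. If $\sigma=-$, their modes $j\le n$ also vanish at $-t$. Put $\widetilde H_t=\widetilde H_t^+\oplus\widetilde H_t^-$.

By Neumann bracketing, the spectrum below $(n+1)^2$ is discrete. The eigenfunctions of $\widetilde H_t^\sigma$ with eigenvalue $E\in W$ are exactly the waves satisfying
$$a_j=\sigma e^{2itk_j}b_j\qquad(j\le n),\tag{20}$$
with their modes $j\le n$ cut off at $x=-t$. We prove the theorem for $\widetilde H_t$ first, and return to $H_t$ in §3.4.

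### 3.2. Every eigenfunction in the window is close to $\psi$

**Lemma 5.** Fix $\sigma$. Let $u^{(i)}$ be orthonormal eigenfunctions of $\widetilde H_t^\sigma$ with eigenvalues $E_i(t)$. Then
$$\int_I\ \sum_{E_i(t)\in W}\mu(u^{(i)})\,dt\le2\pi\,\ell\,|W| .$$

*Proof.* Changing $t$ to $t+\tau$ is equivalent to using the metric $(1+\tau\varphi(x))^2dx^2+dy^2$, where $\varphi\in C_c^\infty(-t,0)$ has integral $1$. By analytic perturbation theory [Ka, Chapter VII], the discrete eigenvalues and orthonormal eigenfunctions can be chosen locally analytic in $t$.

The $\tau$-derivative at $0$ of the form $\int(|\nabla u|^2-E|u|^2)$ is $-\int\varphi\,p\,dx$, with $p$ as in §2.1. On the eigenspace of $E$ this equals
$$-P(u)=-4\sum_{j\le n}k_j|b_j|^2 .$$
By first order perturbation theory, the analytic eigenfunctions sharing an eigenvalue are orthogonal for the form $P$, and $E_i'(t)=-P(u^{(i)})<0$. Changing variables on each branch, the integral in the lemma becomes
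$$\int_W\ \sum_{(t,i):\ t\in I,\ E_i(t)=E}\frac{\mu(u^{(i)})}{P(u^{(i)})}\,dE .\tag{21}$$

Fix $E$. To each pair $(t,i)$ in this sum associate
$$f=(b_je^{it\xi})_{j\le n}\in\bigoplus_{j\le n}L^2\big((0,2k_j),d\xi\big),\qquad\|f\|^2=\tfrac12P(u^{(i)}).$$
These vectors are mutually orthogonal. For equal values of $t$, this is the orthogonality for $P$ noted above. For $t\ne t'$, (20) and the unitarity of $\mathsf S(E)$ give
$$\langle f,f'\rangle=\sum_jb_j\overline{b_j'}\,\frac{e^{2ik_j(t-t')}-1}{i(t-t')}=\frac{\langle a,a'\rangle-\langle b,b'\rangle}{i(t-t')}=0 .$$

Fix $j<n$. By (16), there is a vector $h$ whose only nonzero component is $e^{it_0\xi}\mathbf 1_{(0,1/\ell)}$ in the $j$-th place. We have $\|h\|^2=1/\ell$. Since $|t-t_0|\le\ell$, we also have $|\langle f,h\rangle|\ge|b_j|/(2\ell)$. Bessel's inequality gives
$$\sum_{(t,i)}\frac{|b_j|^2}{P(u^{(i)})}\le2\ell .$$
Multiply by $2/k_j$ and sum over $j<n$. By (16), the sum in (21) is at most $2\pi\ell$. ∎

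Now let $u$ be an eigenfunction of $\widetilde H_t^\sigma$ with eigenvalue in $W$. On $(-t,0)$, its mode $u_n$ is $\alpha\cos k(x+t)$ if $\sigma=+$, and $\alpha\sin k(x+t)$ if $\sigma=-$. By normalization and (19), $|\alpha|\lesssim1$ and $P_n\lesssim m^2$. The modes $j<n$ have mass $O(\mu(u))$ on $(-t,0)$. So (17) gives
$$\|u-u_ne_n\mathbf 1_{-t<x<0}\|^2+|u_n(0)|^2\lesssim\mu(u)+\gamma .\tag{22}$$

Suppose the right side is small. Then $|\alpha|\asymp1$. If $\sigma\ne\sigma_m$, then (19) gives $|u_n(0)|\ge|\alpha|/2$, contradicting (22). So $\sigma=\sigma_m$. Write $u_n=u_n(0)\cos kx+\alpha'\sin kx$, where $|\alpha'|\le|\alpha|$. By (19) and (22), after multiplying $u$ by a phase,
$$\|u-\psi\|^2\lesssim\mu(u)+\eta_2 .$$

Choose $c_1>0$, and $c_0$ in (18), so small that $\mu(u)\le c_1\varepsilon^2$ implies $\|u-\psi\|\le\varepsilon/2$. By Lemma 5 and Markov's inequality, the condition $\mu(u)\le c_1\varepsilon^2$ holds for all eigenfunctions with eigenvalue in $W$, in both sectors, outside a set of $t$ of measure $O(\ell\eta_2/\varepsilon^2)$.

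Two orthogonal unit vectors cannot both be within $1/2$ of $\psi$. For these $t$, therefore, $\widetilde H_t$ has **at most one** eigenvalue in $W$, counted with multiplicity, and its eigenfunction is within $\varepsilon/2$ of $\psi$.

### 3.3. The window contains an eigenvalue

Take $\sigma=\sigma_m$, and let $E$ be one of $E_\pm=E_0\pm\eta_1/2$. For complex $\tau$ consider the wave with
$$a_n=1,\qquad a_j=\sigma e^{2i\tau k_j}b_j\quad(j<n).\tag{23}$$
Since $\mathsf S(E)$ is unitary, this linear system is uniquely solvable when $\operatorname{Im}\tau>0$. Its determinant is entire, so it is also uniquely solvable for real $\tau$ outside a discrete set, and $b_n(\tau)$ is meromorphic. The identity $|a|=|b|$ reads
$$1-|b_n|^2=\sum_{j<n}\big(1-e^{-4k_j\operatorname{Im}\tau}\big)|b_j|^2.\tag{24}$$

At $\tau_0=t_0+i\ell$, (16) and (24) give
$$\mu(u)\lesssim\ell(1-|b_n|^2)\le2\ell\,|1+b_n| .$$
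Also $P_n\le4k$ and $|u_n(0)|^2=|1+b_n|^2/k$. So (17) yields $|1+b_n|^2\lesssim k\ell|1+b_n|+k^2\ell^2$, that is,
$$b_n(\tau_0)=-1+O(m\ell).\tag{25}$$

Define
$$z(\tau)=\sigma e^{2ik\tau}b_n(\tau),\qquad w(\tau)=i\,\frac{1-z(\tau)}{1+z(\tau)} .$$
By (24), $w$ maps the upper half-plane into itself. On the real axis it is real, finite and nonzero outside a discrete set. Since $\sigma e^{2iq(t_0)t_0}=-1$, (25) gives
$$w(\tau_0)=\tan\big((k-q(t_0))t_0\big)+O(m\ell).$$
For $E=E_\pm$, the main term has sign $\pm$ and size comparable to $\eta_1/m$. Writing $w_\pm$ for the two functions, we conclude that
$$\arg w_+(\tau_0)\lesssim\gamma/\eta_1,\qquad\pi-\arg w_-(\tau_0)\lesssim\gamma/\eta_1 .$$

The functions $\arg w_\pm$ are bounded and harmonic, with boundary values $0$ or $\pi$. The Poisson kernel at $\tau_0$ is at least $1/(2\pi\ell)$ on $I$. Hence
$$w_-(t)<0<w_+(t)\tag{26}$$
for all $t\in I$ outside a set of measure $O(\ell\gamma/\eta_1)$. We include the discrete sets above in this exceptional set.

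Fix such a $t$. Let $u^\pm$ be the waves (23) with $\tau=t$ and $E=E_\pm$, with their modes $j\le n$ cut off at $-t$. Their $n$-th modes are proportional to $e^{ik(x+t)}+\sigma ze^{-ik(x+t)}$. Rescale them and define $G_\pm$ as follows, with $k=k(E_\pm)$.

- If $\sigma=+$, require $(u_n^\pm)'(-t)=-1$, and put $G_\pm=u_n^\pm(-t)=-1/(kw_\pm)$.
- If $\sigma=-$, require $u_n^\pm(-t)=1$, and put $G_\pm=(u_n^\pm)'(-t)=-k/w_\pm$.

In both cases, Green's formula and (26) give
$$(E_+-E_-)\langle u^+,u^-\rangle=G_+-G_-<0.\tag{27}$$
The difference $u^+-u^-$ lies in the domain of $\widetilde H=\widetilde H_t^\sigma$, and
$$(\widetilde H-E_+)(u^+-u^-)=(E_+-E_-)u^- .$$
If $[E_-,E_+]$ contained no spectrum, we would have $u^+=(\widetilde H-E_-)(\widetilde H-E_+)^{-1}u^-$, and this operator would be positive. That contradicts (27). So $\widetilde H_t$ has **at least one** eigenvalue in $[E_-,E_+]$.

### 3.4. Return to the stadium

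Take $t$ outside the two exceptional sets. Then $\widetilde H_t$ has exactly one eigenvalue $\widetilde E$ in $W$. It satisfies $|\widetilde E-E_0|\le\eta_1/2$, and it has an eigenfunction with $\|\tilde u-\psi\|\le\varepsilon/2$.

Let $t_*=\min\mathcal T$. Let $\Xi$ be the operator that multiplies the modes $j>n$ by a fixed smooth cutoff, equal to $1$ for $x\ge-t_*/3$ and to $0$ for $x\le-2t_*/3$.

Consider an eigenfunction $u$ of $H_t$ or $\widetilde H_t$ with eigenvalue $E\in W$. In each sector, its modes $j>n$ are multiples of $\cosh\kappa_j(x+t)$, $\sinh\kappa_j(x+t)$ or $e^{\kappa_jx}$, with $\kappa_j\ge\sqrt n$. Therefore $\Xi u$ lies in the domains of both operators, and
$$\|\Xi u-u\|+\|(\Delta+E)\Xi u\|\lesssim e^{-c\sqrt n}.$$

Applied to $\tilde u$, this shows that $H_t$ has an eigenvalue within $O(e^{-c\sqrt n})$ of $\widetilde E$, hence within $\eta_1$ of $E_0$.

Conversely, let $u$ be an eigenfunction of $H_t$ with $|E-E_0|\le\eta_2$. Apart from $\widetilde E$, the spectrum of $\widetilde H_t$ is at distance at least $\eta_2$ from $E$. So, up to a phase, $\|u-\tilde u\|\lesssim e^{-c\sqrt n}/\eta_2$. For large $n$ there cannot be two orthogonal such eigenfunctions, and $\|u-\psi\|\le\varepsilon$. This proves Theorem 2. ∎

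## 4. Proof of Theorem 1

It suffices to consider $t$ in a compact interval $\mathcal T$.

### Parts (b) and (c)

Let $A=(\log n)^{3/2}$ and $m\le n^{1/4}(\log n)^{-2}$. Cover $\mathcal T$ by $O(1/\ell)$ intervals of length $\ell$. On each, apply Theorem 2 with
$$\eta_1=\eta_2=A\gamma/2,\qquad\varepsilon=A\sqrt\gamma\le(\log n)^{-1/2}.$$
Recall that $|E_{n,m}(t)-E_0|\lesssim\gamma$. For large $n$, the pair $(n,m)$ is therefore realized for all $t\in\mathcal T$ outside a set $\mathcal B_{n,m}$ of measure $O(1/A)$.

Consider the pairs with $2^j\le n<2^{j+1}$, taking $m$ fixed for (b) and all admissible $m$ for (c). Let $X_j(t)$ be the proportion of these pairs for which $t\in\mathcal B_{n,m}$. Then $\int_{\mathcal T}X_j\lesssim j^{-3/2}$, which is summable. Hence $X_j(t)\to0$ for almost every $t$. This proves both density statements.

In (c), the $j$-th block contains $\asymp2^{5j/4}j^{-2}$ pairs, with eigenvalues $\asymp4^j$. The $\psi_{n,m}$ are orthonormal, so distinct realized pairs with large $n$ give non-proportional eigenfunctions. These are orthogonal because their eigenvalues are simple. The counting bound follows.

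### Part (a)

Fix $m$, $n_0$ and $0<\varepsilon<1/12$. Constants may now depend on these. Let $X$ be the set of $t\in\mathcal T$ such that, for every $n\ge n_0$, no eigenpair of $H_t$ satisfies
$$\|u-\psi_{n,m}\|\le9\varepsilon,\qquad|E-E_{n,m}(t)|\le\varepsilon .$$
The exceptional set in (a) is contained in a countable union of such sets. So it suffices to prove $\dim_HX\le6/7$.

For large $n$, take $\ell$, $I$ and $E_0$ as in Theorem 2. Let $\Pi_t$ be the orthogonal projection onto $\psi_{n,m}$, and put
$$\eta=n^{-1/4},\qquad f(E)=\frac{\eta^2}{(E-E_0)^2+\eta^2},\qquad D(t)=\|f(H_t)-\Pi_t\| .$$
We establish three properties of $D$ on $I$.

*(i) $D\le2\varepsilon$ outside a set of measure $O(n^{-3/4})$.* Apply Theorem 2 with $\eta_1=\varepsilon\eta$ and $\eta_2=\eta/\varepsilon$. When its conclusion holds, $f(H_t)$ is within $\varepsilon^2$ of the projection onto $u$. That projection is within $\varepsilon$ of $\Pi_t$.

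*(ii) $D>3\varepsilon$ on $X\cap I$.* Suppose $D(t)\le3\varepsilon$. Then some eigenpair has $f(E)=\|f(H_t)\|\ge1-3\varepsilon$. It follows that $|E-E_0|\le\eta$ and $\|u-\Pi_tu\|\le6\varepsilon$. Up to a phase, $\|u-\psi_{n,m}\|\le9\varepsilon$. Since $n$ is large, $t\notin X$.

*(iii) $D$ has Lipschitz constant $O(n^{9/4})$.* Identify $L^2(S_t)$ unitarily with $L^2(S_{t_0})$ by smoothly stretching a fixed middle part of the rectangle. The operators $H_t$ then have the common domain $H^2\cap H_0^1$ and coefficients smooth in $t$. Elliptic regularity gives
$$\|(H_t-H_{t'})h\|\lesssim|t-t'|\,\|H_{t'}h\| .$$
Since $f(H_t)=\eta\operatorname{Im}(H_t-E_0-i\eta)^{-1}$, the resolvent identity gives
$$\|f(H_t)-f(H_{t'})\|\lesssim n^2\eta^{-1}|t-t'| .$$
Also $\|\Pi_t-\Pi_{t'}\|\lesssim|t-t'|$. This proves (iii).

By (ii) and (iii), the $cn^{-9/4}$-neighbourhood of $X\cap I$ in $I$ lies in $\{D>2\varepsilon\}$. By (i), $X\cap I$ can therefore be covered by $O(n^{3/2})$ intervals of length $n^{-9/4}$.

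Now take any subinterval of $\mathcal T$ of sufficiently small length $r$, and choose $n$ with $r\le n^{-1/2}\le2r$. The part of $X$ in this interval is covered by $O(r^{-3})$ subintervals of length $r^{9/2}$. If $s>6/7$ and $r$ is small, then
$$C\,r^{-3}\,r^{9s/2}\le\tfrac12r^s .$$
Start with a finite cover of $\mathcal T$ by short intervals and iterate. At each step the mesh shrinks, and the sum of the $s$-th powers of the lengths is at least halved. So the $s$-dimensional Hausdorff measure of $X$ is zero for every $s>6/7$. ∎
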